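# On the Depth of Series–Parallel Match Lines in Content-Addressable Memories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A row of a content-addressable memory (CAM) computes the conjunction of its cells. Roth observed that serial connections, which compute disjunctions, can save many cells. We consider match lines with $d$ alternating levels of serial and parallel connections, under arbitrary encodings of the inputs and the states. These are the levels $\Sigma_d$ and $\Pi_d$ of the polynomial hierarchy in communication complexity.

For every $d\ge2$, we show that the two types of level-$d$ match lines are superpolynomially separated. For infinitely many $s$, some family needs only $s$ cells in one type and $2^{\Omega((\log s)^{1+1/(4d-4)})}$ cells in the other. Thus the polynomial-size communication hierarchy is infinite, and no encoding complements an ordinary CAM at polynomial cost. The proof uses a recent geometric lower bound for tensors.

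We also obtain two exponential separations. One bounds the number of rows in a CAM of polynomial width, and the other holds at every level when the input encoding preserves order.

## I. Introduction

Write $\mathbb B=\{0,1\}$ and $[b\rangle=\{0,1,\ldots,b-1\}$. Logarithms are to base 2. Following Roth [1], a CAM cell receives an input $u$ and holds a state $\vartheta$, both from $\mathbb B_\bullet=\{\bullet,0,1,*\}$. Its output $\mathrm T(u,\vartheta)$ is 1 if $u=*$, or $\vartheta=*$, or $u=\vartheta\in\mathbb B$, and is 0 otherwise. The function $\mathrm T$ is nondecreasing in each argument under the order $\bullet\preceq0,1\preceq*$.

We regard a family of Boolean functions on a finite set $X$, indexed by a finite set $Y$, as one function $F:X\times Y\to\mathbb B$. Its complement is $\overline F=1-F$. From now on, a *cell* is a function
$$(x,y)\mapsto \mathrm T(u(x),\vartheta(y)),$$
where the encodings $u:X\to\mathbb B_\bullet$ and $\vartheta:Y\to\mathbb B_\bullet$ are arbitrary and may differ from cell to cell.

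A single cell is both a $\Sigma_0$ network and a $\Pi_0$ network. For $d\ge1$:

- a *$\Sigma_d$ network* is a disjunction (serial connection) of one or more $\Pi_{d-1}$ networks;
- a *$\Pi_d$ network* is a conjunction (parallel connection) of one or more $\Sigma_{d-1}$ networks.

Let $\Sigma_d(F)$ and $\Pi_d(F)$ be the smallest numbers of cells in networks of these types that compute $F$. A CAM row is a $\Pi_1$ network. An ordinary CAM with $m$ rows and $\ell$ columns *implements* $F$ if $F(x,y)=1$ exactly when some row matches. It is then a $\Sigma_2$ network with $m\ell$ cells.

Roth determined the optimal row length for several families. For example, equality over $[q\rangle$ takes $\Theta(\log q)$ cells, while its complement takes $\Theta(q)$. He also pointed out that serial connections reduce the latter cost. We ask whether this phenomenon recurs at every depth, or whether, with good enough encodings, some fixed depth is as economical as all greater depths.

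This question is well known in another language. Up to a constant factor in size, our networks are the depth-$d$ formulas over combinatorial rectangles. Thus $\log\Sigma_d(F)$ and $\log\Pi_d(F)$ are, up to constant factors, the alternating communication costs of Babai, Frankl, and Simon [2]. Separating the levels of their hierarchy is a long-standing problem (see [3] for a recent discussion).

For decades, only very weak explicit lower bounds were known even for $d=2$ [4], [5]. Recently, Cao, Qi, and Wang, and also Kominers and Thaler, showed that inner product lies outside the entire hierarchy (see [6] and the account in [7, §1.1], which also cites Williams). Their proofs use the tensor geometry of OpenAI [8]. Wunderlich [7] extended the result to randomized PP protocols. We use the same geometry to obtain separations *within* the hierarchy. We know of no earlier superpolynomial separation between $\Sigma_d$ and $\Pi_d$ for any $d\ge2$.

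Three families will be used. The first two are
$$\mathrm P_n(x,y)=\sum_{j=1}^n x_jy_j \bmod 2,\qquad
\mathrm Q_{r,n}(x,y)=\bigwedge_{i=1}^r \mathrm P_n\bigl(x^{(i)},y^{(i)}\bigr),$$
where the arguments of $\mathrm Q_{r,n}$ consist of $r$ blocks of $n$ bits each. The third, $\mathrm S_{d,t}$, is a Sipser function with addressed variables, and is defined in Section IV.

### A. Summary of results

Our main result places no restriction on the encodings.

**Theorem 1.** *Let $d\ge2$ and $\gamma=1+1/(4d-4)$. For infinitely many $s$, there are $r,n\le(\log s)^{O(d)}$ such that*
$$\Pi_d(\mathrm Q_{r,n})\le s\qquad\text{and}\qquad \Sigma_d(\mathrm Q_{r,n})\ge 2^{(\log s)^\gamma/20}.$$

For $d=2$, this gives an ordinary $4s\times4s$ CAM whose complement requires $2^{\Omega((\log s)^{5/4})}$ cells. For general $d$, it shows that each additional level gives a superpolynomial saving (Corollary 10).

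In practice, the width of a CAM is much more constrained than its number of rows. With the width bounded, a separation becomes exponential.

**Theorem 2.** *There are absolute constants $c,C>0$ such that the following hold.*

*(a) Every $m\times\ell$ CAM that implements $\mathrm P_n$ satisfies $\log(2m)\ge cn/\log^4(2\ell)$.*

*(b) For all $r,\ell\ge1$, some family $F$ has $\Pi_5(F)\le r\cdot2^{C\log^{4/5}(2\ell)}$ and requires more than $2^r$ rows on every CAM with $\ell$ columns.*

When $\ell$ is polynomial in $r$, part (b) gives a network of $s=r^{1+o(1)}$ cells that requires $2^{s^{1-o(1)}}$ rows. This is nearly the largest possible gap, since expanding a network into a disjunction of conjunctions gives a CAM with $s$ columns and at most $2^s$ rows.

Finally, we obtain an exponential gap at every level by restricting only the input encodings. When the inputs are sets, call $u$ *order-preserving* if $x\subseteq x'$ implies $u(x)\preceq u(x')$.

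**Theorem 3.** *For every $d\ge2$ there is $\varepsilon>0$ such that the following holds for all large $t$. With order-preserving input encodings and arbitrary state encodings, $\mathrm S_{d,t}$ has a $\Pi_d$ network of $4t^{2d}$ cells, while every $\Sigma_d$ network for it has at least $2^{t^\varepsilon}$ cells.*

These results fall short of separating the classes of [2], which allow any polylogarithmic cost. That would require Theorem 1 with $\gamma$ arbitrarily large.

Two results are used without proof. Theorems 1 and 2 rely on the geometric theorem stated in Section II. Theorem 3 relies on Håstad's depth hierarchy theorem, stated in Section IV.

### B. Some simple observations

For Boolean functions $a(x)$ and $b(y)$, both $a\wedge b$ and $a\vee b$ are cells. For the first, encode true by $1$ and false by $\bullet$. For the second, encode true by $*$ and false by $\bullet$. Also, fixing some bits of $x$ or $y$ in a network yields a network of the same type and size.

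**Proposition 4.** *For $d\ge1$, we have $\Sigma_d(\overline F)\le4\,\Pi_d(F)$ and $\Pi_d(\overline F)\le4\,\Sigma_d(F)$.*

*Proof.* For $i\in\mathbb B$, let $a_i$ and $b_i$ be the truth values of $i\preceq u$ and $i\preceq\vartheta$. As in [1, Remark 1],
$$\mathrm T(u,\vartheta)=(a_0\vee b_1)\wedge(a_1\vee b_0).$$
The complement of a cell is therefore a disjunction of two cells. By distributivity, it is also a conjunction of four cells. Apply De Morgan's laws to the network, and use whichever form merges with the new bottom level. ∎

Put $c_d(n)=\max\{\Pi_d(\mathrm P_n),\Pi_d(\overline{\mathrm P}_n)\}$. By Proposition 4,
$$c_d(n)\le4\max\{\Sigma_d(\mathrm P_n),\Sigma_d(\overline{\mathrm P}_n)\}.\tag{1}$$
The usual bounded-depth construction for parity gives the next bound.

**Proposition 5.** *For $d,b\ge1$, we have $c_d(b^d)\le4^{bd}$.*

*Proof.* Every $F$ is the conjunction, over $x'\in X$, of the cells "$x\ne x'$ or $F(x',y)=1$". Hence $c_1(b)\le2^b$.

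Now split the arguments of $\mathrm P_{bn}$ into $b$ blocks. Each of $\mathrm P_{bn}$ and $\overline{\mathrm P}_{bn}$ is a disjunction, over $2^{b-1}$ lists of block values, of a conjunction of $b$ block tests. By (1),
$$c_{d+1}(bn)\le4\cdot2^{b-1}b\,c_d(n)\le4^bc_d(n).$$
The claim follows by induction on $d$. ∎

## II. The family $\mathrm P_n$

In this section we show that a small network cannot accept a dense set on which $\mathrm P_n$ is constant. The *density* of a subset of $X\times Y$ is its probability under the uniform distribution.

The first lemma is standard [9], [10]. Its proof is given in the Appendix.

**Lemma 6.** *Suppose that $F$ is computed by a $\Pi_h$ network with $s$ cells and $g$ gates, where $h\ge1$. Let $\tau$ be a positive integer. Outside a set of density at most $2^{-\tau}$, the matrix $F$ equals a real matrix of rank at most $2^\rho$, where*
$$\rho=\bigl(4(\tau+\lceil\log g\rceil)(\log s+2)\bigr)^h\log(4s+1).$$

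We next state the geometric input. A *placed tensor* is a complex tensor each of whose indices is attached to a point of the Euclidean plane. A *wire* of dimension $D$ between points $p$ and $p'$ is the tensor $\sum_{i=1}^D e_i\otimes e_i$, with one index at each point.

Let $N=2^n$. We place an operator on $\mathbb C^N\otimes\mathbb C^N$ on a rectangle as follows. The inputs are at the top corners, the outputs are at the bottom corners, and the first factor is on the left. Let $\mathsf W$ be the swap, $e_x\otimes e_y\mapsto e_y\otimes e_x$. Its Frobenius norm is $\|\mathsf W\|=N$.

**Geometric theorem** (OpenAI [8], in the form stated in [7, §3]). *There is a function $\mathcal P$ from placed tensors to $\mathbb R\cup\{-\infty\}$ with the following properties.*

- **(G1)** *A wire has value $\|p-p'\|\log D$, and $\mathcal P(A\otimes B)\le\mathcal P(A)+\mathcal P(B)$.*
- **(G2)** *Applying a linear map to the indices at one point, including contracting them, does not increase $\mathcal P$. Multiplication by a nonzero scalar preserves $\mathcal P$, and $\mathcal P(0)=-\infty$.*
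- **(G3)** *For tensors of one format, on points whose convex hull has semiperimeter $\Delta>0$,*
$$\mathcal P(A_1+\cdots+A_J)\le\max_j\mathcal P(A_j)+\Delta\log J.$$
- **(G4)** *Let $Z$ be an operator placed on a rectangle of height 3 and width $w\in(0,1]$. If its entries lie in $2^{-6n}\mathbb Z$ and $\|Z-\mathsf W\|\le N/64$, then*
$$\mathcal P(Z)\ge2n\sqrt{9+w^2}-32.$$

Properties (G1)–(G3) are Rules 1–3 of [7, §3]. Property (G4) is [7, Lemma 3.1] with the divisible error term set to zero.

The next lemma adapts the argument of [7, §§5.2 and 6]. Its two wire diagrams come from Kominers and Thaler, the signed translations from Alman and Williams [11], and the Fourier conjugation from [8]. We choose the parameters so that a set of density $2^{-a}$ incurs a loss only linear in $a$.

**Lemma 7.** *Let $R\subseteq\mathbb B^n\times\mathbb B^n$ have density $\mu\ge2^{-a}$, and suppose that $\mathrm P_n$ is constant on $R$. Let $\tau\ge156a+3640$ and $\rho\ge0$. Suppose that $1_R=L+E$, where $\operatorname{rank}L\le2^\rho$ and the support of $E$ has density at most $2^{-\tau}$. Then*
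$$n\le\tau+1521\rho^2/\tau.$$

*Proof.* We may assume that $n>\tau$. Put $w=\sqrt{\tau/(4n)}<1$. For an $N\times N$ matrix $M$, let $D(M)$ be the diagonal operator
$$e_x\otimes e_y\mapsto M(x,y)\,e_x\otimes e_y,$$
placed on $[0,w]\times[0,1]$. This rectangle has semiperimeter less than 2.

*Step 1: the operator $D(1_R)$.* Take two vertical wires of dimension $N$, and a wire of dimension at most $2^\rho$ along the top edge. Inserting the factors of a rank decomposition of $L$ at the top corners produces $D(L)$. Thus $\mathcal P(D(L))\le2n+w\rho$.

If $E\ne0$, join $(w/2,1/4)$ to $(w/2,3/4)$ by a wire indexed by the support of $E$. Join each of these two points to its two nearest corners by wires of dimension $N$. At both points, require the labels of the corner wires to agree with the pair $(x,y)$ on the middle wire. At one of them, also insert the coefficient $E(x,y)$. This produces $D(E)$, so
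$$\mathcal P(D(E))\le\tfrac12(2n-\tau)+n\sqrt{1+4w^2}\le2n-\tfrac\tau2+2nw^2=2n.$$
By (G3),
$$\mathcal P(D(1_R))\le2n+w\rho+2.\tag{2}$$

*Step 2: summing translates.* Let $H(x,y)=(-1)^{\mathrm P_n(x,y)}$, and let $\epsilon$ be its value on $R$. On a translate $R'=R+(\xi,\eta)$, with addition modulo 2, we have
$$H(x,y)=\epsilon\,H(\xi,\eta)H(x,\eta)H(\xi,y).$$
Hence $D(H\cdot1_{R'})$, where the product is entrywise, is obtained from $D(1_R)$ by permutations and sign changes at the corners. It too satisfies the bound (2).

Put $J=\lceil2^{16}/\mu\rceil\le2^{a+17}$ and $\lambda=J\mu\in[2^{16},2^{16}+1]$. Let $M$ be the sum of $H\cdot1_{R'}$ over $J$ independent uniform translates. By (G3), every outcome satisfies
$$\mathcal P(D(M))\le2n+w\rho+2a+36.\tag{3}$$
Each entry $M(x,y)$ is $H(x,y)$ times a binomial variable with parameters $J$ and $\mu$. Therefore
$$\mathbb E M=\lambda H,\qquad \mathbb E\,D(M)^2=\lambda^2(1+\delta)I,\qquad\text{where }\delta=\frac{1-\mu}{\lambda}\le2^{-16}.\tag{4}$$

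*Step 3: approximating the swap.* Let $G=H/\sqrt N$, which is symmetric and orthogonal. Put $G_1=G_3=I\otimes G$ and $G_2=G\otimes I$. By orthogonality of characters, $G_1D(H)G_1$ permutes the basis by $(x,y)\mapsto(x,x+y)$. Likewise, $G_2D(H)G_2$ acts by $(x,y)\mapsto(x+y,y)$. The product of the three operators $G_iD(H)G_i$ is thus $\mathsf W$.

Take independent copies $M_1,M_2,M_3$ of $M$. Set $U_i=G_iD(M_i)G_i$ and $U=U_3U_2U_1$. By (4),
$$\mathbb EU=\lambda^3\mathsf W,\qquad \mathbb E\,U_i^{\mathsf T}U_i=\lambda^2(1+\delta)I.$$
Averaging over $U_3$, $U_2$, and $U_1$ in turn gives $\mathbb E\|U\|^2=\lambda^6(1+\delta)^3N^2$. Consequently,
$$\mathbb E\|\lambda^{-3}U-\mathsf W\|^2=\bigl((1+\delta)^3-1\bigr)N^2\le2^{-14}N^2.$$
Fix an outcome with $\|\lambda^{-3}U-\mathsf W\|\le2^{-7}N$, and let $Z=2^{-48}U$. Since $1\le2^{-48}\lambda^3\le1+2^{-14}$, we get $\|Z-\mathsf W\|\le N/64$. The entries of $Z$ lie in $2^{-3n-48}\mathbb Z$. This is contained in $2^{-6n}\mathbb Z$, because $n>\tau\ge16$.

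*Step 4: comparing the bounds.* Stack three rectangles of height 1, with $U_1,U_2,U_3$ placed on them from top to bottom. The conjugations by $G_i$ act at the corners, and the product $U$ is obtained by contractions at shared corners. By (G1), (G2), (G4), and (3),
$$2n\sqrt{9+w^2}-32\le3(2n+w\rho+2a+36).$$
Since
$$2n\bigl(\sqrt{9+w^2}-3\bigr)=\frac{\tau/2}{\sqrt{9+w^2}+3}\ge\frac\tau{13},$$
it follows that
$$\frac\tau{13}\le3w\rho+6a+140\le3w\rho+\frac\tau{26}.$$
Thus $w\rho\ge\tau/78$. Substituting the value of $w$ gives $n\le1521\rho^2/\tau$. ∎

**Proposition 8.** *There is an absolute constant $C_0$ with the following property. Suppose that a row of $\ell$ cells accepts a set of density at least $2^{-a}$ on which $\mathrm P_n$ is constant, where $a$ is a positive integer. Then*
$$n\le C_0\,a\log^4(2\ell).$$

*Proof.* Apply Lemma 6 with $h=g=1$ and $\tau=156a+3640$. It gives $\rho=O(\tau\log^2(2\ell))$. Now apply Lemma 7. ∎

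*Proof of Theorem 2(a).* The set $\mathrm P_n^{-1}(1)$ has density $(1-2^{-n})/2\ge1/4$. Some row therefore accepts a subset of it of density at least $1/(4m)$. Apply Proposition 8 with $a=\lceil\log m\rceil+2$. ∎

For comparison, split $x$ into blocks of $b$ bits and assign $2^b$ columns to each block. One row for each odd-weight list of block values then suffices. Thus $\log m=O(n/\log\ell)$ is attainable for $n^2\le\ell\le2^n$, and Theorem 2(a) is tight up to the power of $\log\ell$.

**Proposition 9.** *For each $d\ge2$ there is $C_d$ such that, for all integers $k\ge1$,*
$$c_d(n)\le2^k\quad\Longrightarrow\quad n\le C_d\,k^{4d-3}.$$

*Proof.* By Proposition 4, $\mathrm P_n$ has a $\Sigma_d$ network with at most $s=2^{k+2}$ cells. One of its $\Pi_{d-1}$ subnetworks accepts a subset of $\mathrm P_n^{-1}(1)$ of density at least $2^{-a}$, where $a=k+4$. This subnetwork has at most $ds$ gates.

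Take $\tau=156a+3640=\Theta(k)$. Lemma 6 gives $\rho=O_d(k^{2d-1})$, and Lemma 7 then gives $n=O_d(k^{4d-3})$. ∎

## III. The family $\mathrm Q_{r,n}$

Propositions 5 and 9 are too far apart to separate neighboring levels directly. Instead, we start from the longest inner product that a level can compute at a given cost. If conjunctions of such inner products were cheap in the opposite type, the same level could compute a much longer one. Repeating this step would violate Proposition 9. This is an alternation-trading argument, a method familiar from time–space lower bounds (see, e.g., [12]).

*Proof of Theorem 1.* Put $\sigma=4d-3\ge5$, so that $\gamma=\sigma/(\sigma-1)$. Let $\nu(k)$ be the largest $n$ with $c_d(n)\le2^k$. By Proposition 5, $\nu(k)\to\infty$. By Proposition 9,
$$\theta(k):=\nu(k)/k^\sigma\le C_d.\tag{5}$$
For large $k$, let
$$r=r(k)=\lfloor k^\gamma/6\rfloor,\qquad F_k=\mathrm Q_{r,\nu(k)}.$$
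A conjunction of $\Pi_d$ networks is a $\Pi_d$ network, so $\Pi_d(F_k)\le r2^k\le4^k$.

We claim that $\Sigma_d(F_k)>2^{r(k)}$ for infinitely many $k$. Suppose instead that
$$\Sigma_d(F_k)\le2^{r(k)}\qquad\text{for all }k\ge k_0.\tag{6}$$
Increase $k_0$ so that $\nu(k)\ge2$ and $3r(k)\ge k$ whenever $k\ge k_0$.

Fix such a $k$, and put $n=\nu(k)-1$. For $z\in\mathbb B^r$, consider the test
$$\mathrm P_n\bigl(x^{(i)},y^{(i)}\bigr)=z_i\qquad\text{for all }i=1,\ldots,r.$$
It is obtained from $F_k$ by fixing the last bit of the $i$th block to $1$ in the first argument and to $1-z_i$ in the second. By (6), it has a $\Sigma_d$ network with at most $2^r$ cells.

Each of $\mathrm P_{rn}$ and $\overline{\mathrm P}_{rn}$ is a disjunction of $2^{r-1}$ such tests, and this disjunction merges with their top gates. Hence, by (1),
$$c_d(rn)\le4\cdot2^{r-1}\cdot2^r\le2^{3r}.$$
Thus $\nu(3r)\ge rn\ge r\nu(k)/2$. Since $r^{\sigma-1}\le k^\sigma/6^{\sigma-1}$, we obtain
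$$\theta(3r)\ge\frac{k^\sigma}{2\cdot3^\sigma r^{\sigma-1}}\,\theta(k)\ge\frac{2^{\sigma-2}}{3}\,\theta(k)\ge2\theta(k).$$
As $3r\ge k_0$, this step can be repeated indefinitely. That contradicts (5) and proves the claim.

For each $k$ given by the claim, take $s=4^k$. Since $6\cdot2^\gamma<15$, we have $r(k)\ge(\log s)^\gamma/20$ when $k$ is large. The bounds on $r$ and $n$ in the theorem follow from the definition of $r(k)$ and from (5). ∎

**Corollary 10.** *Let $d\ge2$ and let $\gamma$ be as in Theorem 1.*

*(a) For infinitely many $s$, some family has a $\Pi_{d+1}$ network with at most $5s$ cells, while its $\Sigma_d$ and $\Pi_d$ networks all have $2^{\Omega((\log s)^\gamma)}$ cells.*

*(b) For each fixed $c\ge1$, the communication problems on $n$-bit inputs with $\Sigma_d$ cost $O(\log^cn)$ are not closed under complement. Thus the hierarchy with cost $O(\log^cn)$ is infinite.*

*Proof.* (a) With $F$ as in Theorem 1, take $F(x,y)\wedge\overline F(x',y')$. Both $F$ and $\overline F$ are restrictions of this family. The upper and lower bounds now follow from Proposition 4.

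(b) The arguments of $F_k$ have $k^{O(d)}$ bits. Pad them to length $n=2^{\lceil k^{1/c}\rceil}$, using at most one $k$ for each length and a constant function at all other lengths. The $\Pi_d$ cost is $O(\log^cn)$. The $\Sigma_d$ cost is $\Omega(\log^{c\gamma}n)$ at infinitely many lengths. ∎

*Proof of Theorem 2(b).* Let $b$ be the least positive integer with $b^5>3C_0\log^4(2\ell)$, and take $F=\mathrm Q_{r,b^5}$. By Proposition 5,
$$\Pi_5(F)\le r\,4^{5b}\le r\cdot2^{C\log^{4/5}(2\ell)}.$$
The set $F^{-1}(1)$ has density at least $4^{-r}$, and $\mathrm P_{rb^5}$ equals $r\bmod2$ on it. If $2^r$ rows sufficed, one of them would accept a subset of density at least $2^{-3r}$. Proposition 8 would then give $rb^5\le3C_0r\log^4(2\ell)$, contrary to the choice of $b$. ∎

## IV. The family $\mathrm S_{d,t}$

Let $V$ be a set of size $t^d$. Let $f:\mathbb B^V\to\mathbb B$ be the read-once formula of depth $d$ with a conjunction at the top, alternating levels, and fan-in $t$ at every gate. Put $q=4|V|$ and $A=V\times[q\rangle$. For $x\subseteq A$ and $y\in[q\rangle^V$, define
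$$\mathrm S_{d,t}(x,y)=f(z),\qquad\text{where } z_v=1\iff(v,y_v)\in x.$$

We use the following form of Håstad's result [13].

**Håstad's theorem.** *For each $h\ge2$ there is $\eta>0$ such that the following holds for all large $t$. The alternating read-once formula of depth $h$ and fan-in $t$, with either top gate, has no depth-$h$ circuit with bottom fan-in at most $t^\eta$ and size at most $2^{t^\eta}$.*

A depth hierarchy for monotone formulas without input encodings was obtained earlier in [14]. Our task is to eliminate the encodings. For $y\in[q\rangle^V$ and $z\in\mathbb B^V$, let
$$x^-(y,z)=\{(v,y_v):z_v=1\},\qquad x^+(y,z)=A\setminus\{(v,y_v):z_v=0\}.$$
These are the smallest and largest inputs from which $y$ reads the word $z$.

The proof of the next lemma fixes a maximal set of unusually likely coordinates, a device from query-to-communication lifting [15].

**Lemma 11.** *Let $a$ be a nondecreasing Boolean function on the subsets of $A$, and let $k\ge1$. For all but a fraction $2^{-k}$ of the words $y$, there is a CNF $g_y$ of width at most $k$ such that*
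$$a(x^-(y,z))\le g_y(z)\le a(x^+(y,z))\qquad\text{for all }z\in\mathbb B^V.\tag{7}$$
*The same holds with a DNF in place of a CNF.*

*Proof.* For $K\subseteq V$, let $z^K$ be the word whose zeros lie exactly on $K$. Let $g_y$ consist of all clauses $\bigvee_{v\in K}z_v$ with $|K|\le k$ and $a(x^-(y,z^K))=0$. If $z$ violates such a clause, then $z\le z^K$. The left inequality in (7) therefore always holds.

Suppose that the right inequality fails for more than a fraction $2^{-k}$ of the words $y$. For each such $y$, choose $z(y)$ with
$$g_y(z(y))=1,\qquad a(x^+(y,z(y)))=0.\tag{8}$$
Draw $y$ uniformly from these words, and write $\omega_v=(y_v,z(y)_v)$. Choose a largest set $I\subseteq V$ for which some value $\alpha$ satisfies
$$\Pr[\omega_I=\alpha]\ge(2/q)^{|I|}.$$
The empty set qualifies, so $I$ exists. The probability on the left is at most $2^kq^{-|I|}$, so $|I|\le k$.

Condition on $\omega_I=\alpha$. By maximality, for each $v\notin I$, every value of $\omega_v$ has probability less than $2/q$. Every value of $y_v$ thus has probability less than $4/q=1/|V|$. Fix one word $y$ satisfying the condition. By the union bound, some $y'$ also satisfies it and has $y'_v\ne y_v$ for all $v\notin I$.

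Let $K=\{v\in I:z(y)_v=0\}$. The words $z(y)$ and $z(y')$ agree on $I$, and the words $y$ and $y'$ differ everywhere outside $I$. Hence
$$x^-(y,z^K)\subseteq x^+(y',z(y')).$$
By (8) and monotonicity, $a(x^-(y,z^K))=0$. So $g_y$ contains the clause on $K$. But $z(y)$ violates this clause, contradicting (8).

For the DNF version, apply the CNF version to $x\mapsto1-a(A\setminus x)$, and use the identity $A\setminus x^-(y,z)=x^+(y,\overline z)$. ∎

*Proof of Theorem 3.* For the upper bound, the bit $z_v$ is the disjunction, over $i\in[q\rangle$, of the cells "$(v,i)\in x$ and $y_v=i$". It is also the conjunction of the cells "$(v,i)\in x$ or $y_v\ne i$". Both forms have order-preserving input encodings. Substituting the one that merges with the bottom level of $f$ gives a $\Pi_d$ network with $q|V|=4t^{2d}$ cells.

For the lower bound, take a $\Sigma_d$ network with $s$ cells and order-preserving input encodings $u_1,\ldots,u_s$. Put $k=\lceil\log s\rceil+3$. Apply Lemma 11 to the $4s$ nondecreasing functions $x\mapsto\mathrm T(u_j(x),\vartheta)$, where $\vartheta\in\mathbb B_\bullet$. Use CNFs if the bottom gates of the network are conjunctions, and DNFs otherwise. Since $4s2^{-k}<1$, some word $y$ satisfies (7) for all these functions.

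Fix this $y$, which determines the states, and replace each cell by its formula $g_y$. The resulting circuit has depth $d+1$, a disjunction at the top, bottom fan-in at most $k$, and size $O_d(s(|V|+1)^k)$. All its gates are monotone. By (7), its value at $z$ lies between
$$\mathrm S_{d,t}(x^-(y,z),y)\quad\text{and}\quad\mathrm S_{d,t}(x^+(y,z),y).$$
Both values equal $f(z)$, so the circuit computes $f$.

The disjunction of $t$ copies of this circuit, on disjoint variables, still has depth $d+1$ and bottom fan-in at most $k$. It computes the alternating read-once formula of depth $d+1$. Håstad's theorem gives $k=\Omega(t^\eta/\log t)$, and hence $s\ge2^{t^{\eta/2}}$ for large $t$. ∎

## V. Discussion

No fixed depth of serial and parallel connections can simulate all greater depths at polynomial cost, whatever the encodings. Two gaps remain in Theorem 1.

First, the theorem holds for infinitely many sizes, and we have not proved it for all large sizes. Its block length $\nu(k)$ is also defined by an optimization whose value we do not know.

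Second, its gap is only quasipolynomial. If the exponent $4d-3$ in Proposition 9 were lowered to $\sigma$, the same proof, with different constants, would give $\gamma=\sigma/(\sigma-1)$. However, Proposition 5 forces $\sigma\ge d$, so this argument cannot go beyond $\gamma=d/(d-1)$. A separation at all polylogarithmic costs therefore needs a further idea. Theorem 3 shows that any collapse at those costs would have to use input encodings that do not preserve order.

## Appendix: Proof of Lemma 6

Consider a disjunction of at most $s$ bits $z_i$, and put $\tau'=\tau+\lceil\log g\rceil$. For each $j=0,1,\ldots,\lceil\log s\rceil$, draw $4\tau'$ independent sets $K$, each containing every index independently with probability $2^{-j}$. Let
$$p(z)=\prod_K\Bigl(1-\sum_{i\in K}z_i\Bigr).$$
This real polynomial has degree at most $4\tau'(\log s+2)$, and $p(0)=1$.

Suppose that $z$ has weight $v\ge1$, and take $j=\lceil\log v\rceil$. A set drawn at this rate contains exactly one index with $z_i=1$ with probability
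$$v2^{-j}(1-2^{-j})^{v-1}>1/6$$
(for $v=1$, the probability is 1). Thus $p(z)\ne0$ with probability at most $(5/6)^{4\tau'}\le2^{-\tau'}$. So $1-p$ computes the disjunction with this error probability. Conjunctions are handled by complementing the inputs and the output.

Replace every gate of the network by such a polynomial. On each input pair, the composite errs with probability at most $g2^{-\tau'}\le2^{-\tau}$. Some fixed choice of the polynomials therefore errs on a set of density at most $2^{-\tau}$.

The composite has degree at most $D=(4\tau'(\log s+2))^h$ in the cells. Each cell is a sum of at most four rank-one matrices, one for each value of its input symbol. An entrywise product of rank-one matrices has rank at most one. Hence the composite has rank at most $(4s+1)^D$. ∎

## References

[1] R. M. Roth, "On the implementation of Boolean functions on content-addressable memories," arXiv:2305.13159, 2023.

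[2] L. Babai, P. Frankl, J. Simon, "Complexity classes in communication complexity theory," *Proc. 27th FOCS*, 1986, pp. 337–347.

[3] T. Watson, "Pseudodeterminism and MA ≠ NP$^{\mathrm{BPP}}$ in communication complexity," arXiv:2608.26425, 2026.

[4] P. Pudlák, V. Rödl, P. Savický, "Graph complexity," *Acta Inform.*, 25 (1988), 515–535.

[5] S. V. Lokam, "Graph complexity and slice functions," *Theory Comput. Syst.*, 36 (2003), 71–88.

[6] "Separating $\mathsf{PH}^{\mathrm{cc}}$ from $\mathsf{PSPACE}^{\mathrm{cc}}$ via Walsh–Hadamard rigidity," arXiv:2612.21418, 2026.

[7] H. Wunderlich, "Inner product is hard for randomized PP protocols," arXiv:2612.35214, 2026.

[8] OpenAI, "Euclidean geometry in the asymptotic spectrum of tensors," and "Arithmetic tensor geometry" (Theorems 5.8 and 8.1), preprints, 2026.

[9] R. Beigel, N. Reingold, D. Spielman, "The perceptron strikes back," *Proc. 6th Structure in Complexity Theory Conf.*, 1991, pp. 286–291.

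[10] J. Tarui, "Probabilistic polynomials, AC$^0$ functions and the polynomial-time hierarchy," *Theor. Comput. Sci.*, 113 (1993), 167–183.

[11] J. Alman, R. Williams, "Probabilistic rank and matrix rigidity," *Proc. 49th STOC*, 2017, pp. 641–652.

[12] R. Williams, "Alternation-trading proofs, linear programming, and lower bounds," *ACM Trans. Comput. Theory*, 5 (2013), Article 6.

[13] J. Håstad, "Almost optimal lower bounds for small depth circuits," in *Randomness and Computation*, Advances in Computing Research, 5 (1989), 143–170.

[14] M. Klawe, W. J. Paul, N. Pippenger, M. Yannakakis, "On monotone formulae with restricted depth," *Proc. 16th STOC*, 1984, pp. 480–487.

[15] M. Göös, S. Lovett, R. Meka, T. Watson, D. Zuckerman, "Rectangles are nonnegative juntas," *SIAM J. Comput.*, 45 (2016), 1835–1869.
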